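\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Action minimizing orbits in the $n$-body problem\\ and the Vlasov--Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2003 Barutello and Terracini proved that the rotating regular polygon minimizes the action among simple choreographies. In other classes of paths in space the minimizers are usually not rigid, and their shape is unknown. In this work we identify them when the number of bodies is large. We consider $n$ bodies of mass $1/n$ in $\RR^3$ with the exact Newtonian attraction, without cut-off or softening. We first prove that minimizers with fixed ends converge, along subsequences, to solutions of the Vlasov--Poisson equation. Every classical solution is such a limit on a time interval of explicit length, and small dispersive solutions are such limits on arbitrarily long intervals. Then we impose a multiple choreography constraint and show that every spherical, radially nonincreasing mass distribution is a limit of periodic minimizers, uniformly for all times. In particular, Chenciner's generalized Hip-Hops fill a homogeneous ball. The main tool is a form of Marchal's averaging argument which is uniform in $n$.
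\end{abstract}

{\bf Subj-class:} Dynamical Systems, Variational Methods.

{\bf MSC-class:} 70F10, 70G75, 35Q83, 85A05.

\section{Introduction}

Since the work of Chenciner and Montgomery \cite{CM} and the collision theorems of \cite{Ma,C,FT}, minimization of the action has been a systematic source of solutions of the $n$-body problem. The method says little about the shape of the orbits it produces. Barutello and Terracini \cite{BT} asked whether they are rigid motions, and proved that the absolute minimizer among simple choreographies is the rotating regular polygon. In space this is exceptional. For $n\ge4$ the minimizers among antiperiodic loops, called generalized Hip-Hops in \cite{C}, are never planar, and non-planar minimizers in rotating frames were found numerically in \cite{BT}. Our purpose is to determine what spatial minimizers look like when $n$ is large. The answer is that they look like galaxies.

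We consider $n$ bodies of mass $1/n$ in $\RR^3$, moving according to
\begin{equation}\label{newton}
\ddot q_i=-\frac1n\sum_{j\ne i}\frac{q_i-q_j}{r_{ij}^3},\qquad r_{ij}=|q_i-q_j|,\qquad i=1,\dots,n.
\end{equation}
The Lagrangian and the action are
\[
L=\frac1{2n}\sum_i|\dot q_i|^2+\frac1{n^2}\sum_{i<j}\frac1{r_{ij}},\qquad \cA(q)=\int_0^TL\,dt .
\]
To a motion we associate the empirical measures
\[
f^n_t=\frac1n\sum_i\delta_{(q_i(t),\dot q_i(t))},\qquad \rho^n_t=\frac1n\sum_i\delta_{q_i(t)} .
\]
Convergence of probability measures is always weak convergence, metrized by the bounded Lipschitz distance $d$. The continuum model of stellar dynamics is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+\nabla\Phi\cdot\nabla_vf=0,\qquad
\Phi(t,x)=\int\frac{d\rho_t(y)}{|x-y|},
\end{equation}
where $\rho_t$ is the spatial marginal of $f_t$.

By a \emph{classical solution} we mean a nonnegative $C^1$ solution of mass one whose support in $(x,v)$ is bounded on bounded time intervals. Such solutions exist globally for all $C^1$ compactly supported data \cite{Pf}. Their \emph{characteristics} are the solutions of $\ddot\gamma=\nabla\Phi(t,\gamma)$. We denote by $\pi_f$ the law of $(\gamma(0),\gamma(T))$ when $(\gamma(0),\dot\gamma(0))$ has law $f_0$. We put $\lambda(t)=\sup_x\|D^2_x\Phi(t,x)\|$ and consider the following condition, which excludes conjugate points: for some $\kappa>0$,
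\begin{equation}\label{H}
\int_0^T\big(\dot\xi^2-\lambda\xi^2\big)\,dt\ge\kappa\int_0^T\dot\xi^2\,dt\qquad\text{for all }\xi\in H^1_0(0,T).\tag{H}
\end{equation}
It holds if $T^2\sup\lambda<\pi^2$. Since $\xi(t)^2\le t\int\dot\xi^2$, it also holds if $\int_0^Tt\lambda(t)\,dt<1$. Under \eqref{H} any two points are joined in time $T$ by exactly one characteristic. Our main result is the following.

\begin{theorem}\label{thm1}
Let $f$ be a classical solution of \eqref{VP} satisfying \eqref{H}. Let $(x_i^n,y_i^n)_{i\le n}$ be points of a fixed bounded subset of $\RR^3\times\RR^3$ whose empirical measures converge to $\pi_f$. Let $q^n$ be any minimizer of $\cA$ among the paths with $q_i(0)=x^n_i$ and $q_i(T)=y^n_i$. Then $q^n$ is a collisionless solution of \eqref{newton} on $(0,T)$ and, uniformly on compact subsets of $(0,T)$,
\[
d(f^n_t,f_t)\to0,\qquad \max_{i\le n}\big(|q^n_i-\gamma^n_i|+|\dot q^n_i-\dot\gamma^n_i|\big)\to0,
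\]
where $\gamma_i^n$ is the characteristic from $x_i^n$ to $y_i^n$. If the pairs $(x_i^n,y_i^n)$ are independent with law $\pi_f$, then
\begin{equation}\label{rate}
\EE\,\frac1n\sum_i\int_0^T|\dot q^n_i-\dot\gamma^n_i|^2\,dt\le Cn^{-2/3}.
\end{equation}
\end{theorem}

Applying the theorem on a slightly larger time interval, we see that:
\begin{itemize}
\item[(i)] every classical solution is the limit of exact solutions of \eqref{newton} on any closed interval of length less than $\pi/\sqrt{\sup\lambda}$;
\item[(ii)] if $\int_0^\infty t\lambda\,dt<1$, the same is true on $[0,T]$ for every $T$. This is the case for the small dispersive solutions of Bardos and Degond \cite{BD}, after a dilation of $(x,v)$ which normalizes the mass and does not change $\lambda$.
\end{itemize}

The convergence to \eqref{VP} does not depend on knowing a smooth solution in advance. The ends may be arbitrary, and may contain collisions.

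\begin{theorem}\label{thm2}
Let $T>0$, and suppose that the empirical measures of $(x_i^n,y_i^n)_{i\le n}$ converge to a probability measure $\pi$ on $\RR^3\times\RR^3$. Let $q^n$ be any minimizers of $\cA$ with these ends. Then every subsequence has a further subsequence along which $f^n_t$ converges, locally uniformly in $t\in(0,T)$, to a weak solution of \eqref{VP} with $\rho\in L^2_{loc}((0,T);L^2(\RR^3))$. The density $\rho_t$ depends only on $\pi$ and $T$, so the whole sequence $\rho^n_t$ converges, uniformly on $[0,T]$.
\end{theorem}

The derivation of \eqref{VP} from \eqref{newton} is a long-standing problem. It is classical for Lipschitz forces \cite{BH,Do}. Without a cut-off it has been obtained for forces less singular than $1/r$ by Hauray and Jabin \cite{HJ}, and for locally square integrable forces by Bresch, Duerinckx and Jabin \cite{BDJ}. Neither result covers the force $1/r^2$ in $\RR^3$. For this force, Lazarovici and Pickl \cite{LP} need a cut-off at distance $n^{-1/3+\varepsilon}$, later reduced in \cite{FP}. The theorem of Duerinckx and Serfaty \cite{S} has no cut-off, but concerns monokinetic solutions. To our knowledge it was not known whether a general classical solution of \eqref{VP} is the limit of \emph{any} sequence of solutions of \eqref{newton}, even for a short time.

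We stress what is not proved here. The works just quoted study the initial value problem, for large classes of data. We prescribe the positions at two times, and the velocities are selected by the action. We obtain nothing about typical initial data, and for a general solution nothing beyond the time allowed by \eqref{H}.

Symmetry constraints remove the restriction on time. Fix $\tau>0$ and a permutation $\sigma$ of $\{1,\dots,n\}$ whose cycles all have odd length, and let
\[
\Lambda=\{q\in H^1_{loc}(\RR,\RR^{3n}):\ q_{\sigma(i)}(t)=-q_i(t+\tau)\text{ for all }i,t\}.
\]
If $i$ lies in a cycle of length $p_i$, then $q_i(t+p_i\tau)=-q_i(t)$, and the bodies of this cycle form a simple choreography of frequency $\Omega_i=\pi/(p_i\tau)$. On $\Lambda$ we minimize the mean action $\bar\cA=\tau^{-1}\int_0^\tau L\,dt$.

Let $\rho$ be a bounded, compactly supported probability density which is radial and nonincreasing. Let $M(r)$ be the mass in the ball of radius $r$, and let $\Omega(r)=(M(r)/r^3)^{1/2}$ be the frequency of the circular orbits of radius $r$. Let $\nu$ be the law of $\Omega(|x|)$ under $\rho$. \emph{Einstein's cluster} $f_E$, the Newtonian version of the model in \cite{E}, is the stationary solution of \eqref{VP} with density $\rho$ in which all stars move on circles, with uniformly distributed orientations. We let $n\to\infty$ along a sequence of integers, choosing $\tau$ and $\sigma$ so that
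\begin{itemize}
\item[(a)] all the $\Omega_i$ lie in a fixed interval $[\Omega_-,\Omega_+]\subset(0,\infty)$, and $\frac1n\sum_i\delta_{\Omega_i}\to\nu$;
\item[(b)] $\max_ip_i=o(n^{1/5})$.
\end{itemize}
This is possible for every $\rho$: approximate $\nu$ by a measure with rational weights on finitely many numbers $\pi/(p\tau)$, and take many cycles of each length $p$.

\begin{theorem}\label{thm3}
Assume {\rm(a)} and {\rm(b)}. The absolute minimizers of $\bar\cA$ on $\Lambda$ are collisionless periodic solutions of \eqref{newton}, and for any choice of them
\[
\sup_{t\in\RR}d(\rho^n_t,\rho)\to0,\qquad
\min_\Lambda\bar\cA\to\frac34\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .
\]
Every subsequence has a further subsequence along which $f_t^n$ converges, locally uniformly in $t$, to a weak solution $f$ of \eqref{VP} with density $\rho$. If $\rho$ is not constant near the origin, this convergence is uniform on $\RR$, and $f$ is stationary and coincides with Einstein's cluster up to the sense of rotation of the stars:
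\[
f(x,v)+f(x,-v)=2f_E(x,v).
\]
\end{theorem}

For $\sigma=\mathrm{id}$ and $\tau=\pi$, the class $\Lambda$ is that of the antiperiodic loops of \cite{CD,CV,C}, and $\nu=\delta_1$. Hence \emph{the generalized Hip-Hops converge at all times to the homogeneous unit ball, and their mean action tends to $9/10$.}

The averaging over spheres on which everything rests is Marchal's idea \cite{Ma,C}. We use it on a whole time interval and at all scales, with no blow-up, and this gives estimates independent of $n$. The description of the limit by a measure on paths goes back to Brenier \cite{Br}. The convexity of the gravitational action with respect to the density was used by Loeper \cite{Lo}, and our uniqueness argument is the monotonicity argument of Lasry and Lions \cite{LL}. Lemma \ref{smear} is the smearing inequality of Onsager \cite{On}. The use of the Poincar\'e inequality to identify periodic minimizers follows \cite{CD,BT}.

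The paper is organized as follows. Section \ref{sec2} collects classical facts and Section \ref{sec3} contains the uniform estimates. In Section \ref{sec4} we study the limit problem, and in Section \ref{sec5} we prove Theorems \ref{thm1} and \ref{thm2}. Section \ref{sec6} deals with choreographies, and Section \ref{sec7} discusses the hypotheses.

\section{Preliminaries}\label{sec2}

Let $u$ be a random vector, uniformly distributed on the unit sphere of $\RR^3$. \emph{Newton's theorem} on spherical shells reads
\begin{equation}\label{shell}
\EE\,\frac1{|x+au|}=\frac1{\max(|x|,a)},\qquad x\in\RR^3,\ a\ge0 .
\end{equation}

We write $D(\mu,\mu')=\iint|x-y|^{-1}d\mu(x)\,d\mu'(y)$ and $D(\mu)=D(\mu,\mu)$. If $\mu,\mu'$ are probability measures with finite energies $D(\mu),D(\mu')$, then $D(\mu,\mu')$ is finite and
\begin{equation}\label{posdef}
\Big|\int\varphi\,d(\mu-\mu')\Big|^2\le\frac1{4\pi}\|\nabla\varphi\|_{L^2}^2\,D(\mu-\mu'),\qquad\varphi\in C_c^\infty(\RR^3);
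\end{equation}
see \cite{La}. In particular $D(\mu-\mu')>0$ unless $\mu=\mu'$.

The mean value of a periodic function is denoted by $\langle\cdot\rangle$. If $\gamma(t+\pi/\Omega)=-\gamma(t)$, the Fourier expansion of $\gamma$ gives the \emph{Poincar\'e inequality}
\begin{equation}\label{poin}
\langle|\dot\gamma|^2\rangle\ge\Omega^2\langle|\gamma|^2\rangle ,
\end{equation}
with equality only for $\gamma=a\cos\Omega t+b\sin\Omega t$.

For a path $\gamma$ on $[0,T]$, let $\ell_\gamma$ be the uniform rectilinear motion with the same ends, and put
\[
k(\gamma)=\frac12\int_0^T|\dot\gamma-\dot\ell_\gamma|^2dt=\frac12\int_0^T|\dot\gamma|^2dt-\frac{|\gamma(T)-\gamma(0)|^2}{2T}.
\]
The function $\chi_0(t)=\min(t,T-t)^{2/3}$ belongs to $H^1_0(0,T)$ and satisfies
\begin{equation}\label{chi0}
\frac12\int_0^T\dot\chi_0^2\,dt+\int_0^T\frac{dt}{\chi_0}=\frac{22}3\Big(\frac T2\Big)^{1/3}\le6T^{1/3}.
\end{equation}

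Given any ends, consider the paths $\ell_i+\chi_0u_i$, where $\ell_i$ is rectilinear and the $u_i$ are independent copies of $u$. By \eqref{shell} and \eqref{chi0} their expected action is finite. The action is coercive and weakly lower semicontinuous on the $H^1$ paths with these ends. Hence minimizers exist and have finite action.

\section{Some inequalities}\label{sec3}

Let $q$ be a minimizer of $\cA$ with fixed ends, and fix $i$. If the other bodies are left unchanged, $q_i$ minimizes
\[
S_i(\gamma)=k(\gamma)+\frac1n\sum_{j\ne i}\int_0^T\frac{dt}{|\gamma-q_j|}
\]
among the paths with the same ends.

\begin{lemma}\label{avg}
For every $H^1$ path $\zeta$ with the same ends as $q_i$, and every nonnegative $\chi\in H^1_0(0,T)$,
\begin{equation}\label{star}
S_i(q_i)\le k(\zeta)+\frac12\int_0^T\dot\chi^2dt+\frac1n\sum_{j\ne i}\int_0^T\frac{dt}{\max(|\zeta-q_j|,\chi)} .
\end{equation}
\end{lemma}

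\begin{proof}
Take the expectation of $S_i(q_i)\le S_i(\zeta+\chi u)$. The cross term in the kinetic part vanishes because $\EE u=0$, and the potential part is given by \eqref{shell} and Tonelli's theorem.
\end{proof}

For $0<\delta<T/2$ we put $J_\delta=[\delta,T-\delta]$. The constants in the next statement depend neither on $n$ nor on the ends.

\begin{proposition}\label{est}
A minimizer $q$ has no collision in $(0,T)$ and solves \eqref{newton} there. For every $i$, every $\eta>0$ and all $s,t\in J_\delta$,
\begin{gather}
S_i(q_i)\le6T^{1/3},\label{e1}\\
\frac1n\sum_{j\ne i}\int_{J_\delta}\frac{\one_{\{r_{ij}\le\eta\}}}{r_{ij}^2}\,dt\le\frac{16\,\eta}\delta,\label{e2}\\
|\dot q_i(t)-\dot q_i(s)|\le17\,\delta^{-2/3}|t-s|^{1/3}.\label{e3}
\end{gather}
\end{proposition}

\begin{proof}
Inequality \eqref{e1} follows from \eqref{star} with $\zeta=\ell_{q_i}$ and $\chi=\chi_0$, together with \eqref{chi0}.

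Next take $\zeta=q_i$, and replace $\chi$ by $a\chi$ with $0<a\le1$. Since $S_i(q_i)$ is finite, \eqref{star} becomes
\[
\frac1n\sum_{j\ne i}\int_0^T\Big(\frac1{r_{ij}}-\frac1{a\chi}\Big)_+dt\le\frac{a^2}2\int_0^T\dot\chi^2dt ,
\]
where the integrand is zero at the times when $\chi=0$. We divide by $a^2$ and integrate in $a$, using the identity
\begin{equation}\label{ident}
\int_0^1\Big(\frac1r-\frac1{a\chi}\Big)_+\frac{da}{a^2}=\frac\chi2\Big(\frac1r-\frac1\chi\Big)_+^2 .
\end{equation}
The result is
\[
\frac1n\sum_{j\ne i}\int_0^T\chi\Big(\frac1{r_{ij}}-\frac1\chi\Big)_+^2dt\le\int_0^T\dot\chi^2dt .
\]
Choose $\chi=2\eta\min(1,t/\delta,(T-t)/\delta)$. The right-hand side is $8\eta^2/\delta$. On $J_\delta$ we have $\chi=2\eta$, and where $r_{ij}\le\eta$ the integrand on the left is at least $\eta/(2r_{ij}^2)$. This proves \eqref{e2}.

Suppose that $r_{ij}(t_0)=0$ for some $t_0\in(0,T)$. Since $q\in H^1$, we have $r_{ij}(t)^2\le C|t-t_0|$. Then $r_{ij}^{-2}$ is not integrable near $t_0$, against \eqref{e2}. So there are no collisions in $(0,T)$, and \eqref{newton} holds there as the Euler--Lagrange equation.

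Finally, separating the bodies with $r_{ij}\le\eta$ from the others, we obtain for $s<t$ in $J_\delta$
\[
\int_s^t|\ddot q_i|\le\frac{16\eta}\delta+\frac{t-s}{\eta^2}.
\]
The choice $\eta=(\delta(t-s))^{1/3}$ gives \eqref{e3}.
\end{proof}

The absence of collisions is the theorem of Marchal and Chenciner \cite{Ma,C}. What matters for us is \eqref{e2}: the force exerted on each body by its close neighbours is uniformly integrable in time.

The last inequality of this section holds for arbitrary configurations.

\begin{lemma}\label{smear}
Let $\rho$ be a bounded probability density with potential $\Phi$. Given $q_1,\dots,q_n\in\RR^3$, let $\tilde\rho^n$ be the average of the uniform probability measures on the spheres of centre $q_i$ and radius $n^{-1/3}$. Then
\[
\frac1{n^2}\sum_{i<j}\frac1{r_{ij}}\ge\frac1n\sum_i\Phi(q_i)-\frac12D(\rho)+\frac12D(\tilde\rho^n-\rho)-\Big(\frac12+\frac{2\pi}3\|\rho\|_\infty\Big)n^{-2/3}.
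\]
\end{lemma}

\begin{proof}
Put $\eta=n^{-1/3}$. By \eqref{shell}, the mutual energy of the spheres $i$ and $j$ is at most $1/r_{ij}$, and each sphere has energy $1/\eta$. Hence the left-hand side is at least
\[
\frac12D(\tilde\rho^n)-\frac1{2n\eta}=\int\Phi\,d\tilde\rho^n-\frac12D(\rho)+\frac12D(\tilde\rho^n-\rho)-\frac1{2n\eta}.
\]
Again by \eqref{shell}, the mean of $\Phi$ on the $i$-th sphere is
\[
\Phi(q_i)-\int\Big(\frac1{|y-q_i|}-\frac1\eta\Big)_+\rho(y)\,dy\ge\Phi(q_i)-\frac{2\pi}3\|\rho\|_\infty\eta^2.\qedhere
\]
\end{proof}

\section{A limit problem}\label{sec4}

Let $\cC$ be the space of continuous paths $\gamma:[0,T]\to\RR^3$ which are $C^1$ on $(0,T)$. We give it the topology of uniform convergence of $\gamma$ and locally uniform convergence of $\dot\gamma$. It is a separable Fr\'echet space, and $k$ is lower semicontinuous on it by Fatou's lemma.

For a probability measure $P$ on $\cC$, let $f_t$ be the law of $(\gamma(t),\dot\gamma(t))$, let $\rho_t$ be the law of $\gamma(t)$, and let $\Phi_P(t,\cdot)$ be the potential of $\rho_t$. We call the law of $(\gamma(0),\gamma(T))$ the \emph{ends} of $P$. We put
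\[
S_P(\gamma)=k(\gamma)+\int_0^T\Phi_P(t,\gamma(t))\,dt ,
\]
and we say that $P$ is an \emph{equilibrium} if $\int S_P\,dP<\infty$ and $P$-almost every $\gamma$ minimizes $S_P$ among the $H^1$ paths with the same ends.

\begin{proposition}\label{uniq}
Two equilibria with the same ends have the same densities $\rho_t$.
\end{proposition}

\begin{proof}
Let $P,P'$ be the equilibria. Disintegrating them over their common ends, we obtain a coupling under which the two paths have the same ends. Hence $\int S_P\,dP\le\int S_P\,dP'$, that is,
\[
\int k\,dP+\int_0^TD(\rho_t)\,dt\le\int k\,dP'+\int_0^TD(\rho_t,\rho'_t)\,dt .
\]
All the terms are finite, because $2D(\rho_t,\rho_t')\le D(\rho_t)+D(\rho_t')$. Adding the inequality with $P$ and $P'$ exchanged, we find $\int_0^TD(\rho_t-\rho_t')\,dt\le0$. Thus $\rho_t=\rho'_t$ for almost every $t$, and for every $t$ by continuity.
\end{proof}

In the rest of this section $q^n$ is as in Theorem \ref{thm2}, and $P_n=\frac1n\sum_i\delta_{q^n_i}$.

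\begin{lemma}\label{tight}
The paths $q_i^n-\ell_{q_i^n}$ lie in a fixed compact subset $\cK$ of $\cC$. The sequence $P_n$ is tight, and its limit points have ends $\pi$. If $P_n\to P$, then $f^n_t\to f_t$ uniformly on each $J_\delta$, and $\rho^n_t\to\rho_t$ uniformly on $[0,T]$.
\end{lemma}

\begin{proof}
Let $\cK$ be the set of the $g\in\cC\cap H^1_0$ which satisfy $k(g)\le6T^{1/3}$ and the bound \eqref{e3} for every $\delta$. These conditions bound $g$ in $C^{1/2}([0,T])$ and $\dot g$ in each $C^{1/3}(J_\delta)$, and they are closed. So $\cK$ is compact by Ascoli's theorem, and it contains the given paths by Proposition \ref{est}. The empirical measures of the ends are tight, hence so is $P_n$. The remaining statements follow from the continuity of the map $\gamma\mapsto(\gamma(0),\gamma(T))$ and from Skorokhod's representation theorem.
\end{proof}

\begin{proposition}\label{nash}
Suppose that, along a subsequence, $P_n\to P$ and $q^n_{i_n}\to\gamma$ in $\cC$ for some indices $i_n$. Then $S_P(\gamma)\le6T^{1/3}$, and $\gamma$ minimizes $S_P$ among the paths with the same ends. In particular, every limit point of $P_n$ is an equilibrium.
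\end{proposition}

\begin{proof}
For $\varepsilon>0$, the potential acting on the body $i=i_n$ satisfies
\[
\frac1n\sum_{j\ne i}\frac1{r_{ij}(t)}\ge\int\frac{d\rho^n_t(x)}{\max(|q^n_i(t)-x|,\varepsilon)}-\frac1{n\varepsilon}.
\]
The kernel on the right is bounded and Lipschitz. Letting $n\to\infty$ and then $\varepsilon\to0$, and using the semicontinuity of $k$, we get
\[
S_P(\gamma)\le\liminf S_{i_n}(q^n_{i_n})\le6T^{1/3}.
\]

Let $\zeta$ be an $H^1$ path with the same ends as $\gamma$, and put $\zeta_n=\zeta-\ell_\gamma+\ell_{q^n_{i_n}}$. Then $\zeta_n$ has the ends of $q^n_{i_n}$, we have $k(\zeta_n)=k(\zeta)$, and $\zeta_n\to\zeta$ uniformly. By \eqref{star} with $\chi=\varepsilon\chi_0$,
\[
S_{i_n}(q^n_{i_n})\le k(\zeta)+\frac{\varepsilon^2}2\int_0^T\dot\chi_0^2\,dt+\int_0^T\!\!\int\frac{d\rho^n_t(x)}{\max(|\zeta_n(t)-x|,\varepsilon\chi_0(t))}\,dt .
\]
For each $t\in(0,T)$ the inner integral converges to a number not exceeding $\Phi_P(t,\zeta(t))$. It is dominated by the integrable function $1/(\varepsilon\chi_0)$. Hence $S_P(\gamma)\le S_P(\zeta)+C\varepsilon^2$, and we let $\varepsilon\to0$.

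The last statement follows because every path in the support of $P$ is a limit of paths $q^n_{i_n}$.
\end{proof}

Put $K(x)=-x/|x|^3$. We call $f$ a \emph{weak solution} of \eqref{VP} if the function $t\mapsto\iint|x-y|^{-2}d\rho_t\,d\rho_t$ is locally integrable and, for every test function $\varphi(t,x,v)$ of class $C^1_c$,
\begin{equation}\label{weak}
\iint(\partial_t\varphi+v\cdot\nabla_x\varphi)\,df_t\,dt+\iiint\nabla_v\varphi\cdot K(x-y)\,d\rho_t(y)\,df_t(x,v)\,dt=0 .
\end{equation}

\begin{proposition}\label{limitVP}
If $P$ is a limit point of $P_n$, then $f_t$ is a weak solution of \eqref{VP} on $(0,T)$, and $\rho\in L^2(J_\delta\times\RR^3)$ for every $\delta$.
\end{proposition}

\begin{proof}
For $N>0$, the function $\min(N,|x-y|^{-2})\one_{\{|x-y|<\eta\}}$ is bounded and lower semicontinuous. By \eqref{e2}, its integral against $d\rho^n_t\,d\rho^n_t\,dt$ over $J_\delta$ is at most $16\eta/\delta+NT/n$; the last term accounts for the diagonal. Letting $n\to\infty$ and then $N\to\infty$, we obtain
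\begin{equation}\label{e2lim}
\int_{J_\delta}\iint_{|x-y|<\eta}\frac{d\rho_t(x)\,d\rho_t(y)}{|x-y|^2}\,dt\le\frac{16\eta}\delta .
\end{equation}

Let $\varphi$ be supported in $J_\delta\times\RR^6$. By \eqref{newton}, the measures $f^n_t$ satisfy \eqref{weak} with the convention $K(0)=0$. Let $K_\eta$ be a continuous field which vanishes for $|x|\le\eta/2$, equals $K$ for $|x|\ge\eta$, and satisfies $|K-K_\eta|\le|K|$. Replacing $K$ by $K_\eta$ changes the left-hand side of \eqref{weak} by at most $16\eta\|\nabla_v\varphi\|_\infty/\delta$. This holds for $f^n$ by \eqref{e2}, and for $f$ by \eqref{e2lim}. With the kernel $K_\eta$, the left-hand side is the integral of a bounded continuous function against $P_n\otimes P_n$, so it passes to the limit. Letting $\eta\to0$ gives \eqref{weak}.

Finally, let $\rho_t^{(\eta)}$ be the average of $\rho_t$ over balls of radius $\eta/2$. Then
\[
\|\rho^{(\eta)}_t\|_{L^2}^2\le\frac6{\pi\eta^3}\,(\rho_t\otimes\rho_t)\{|x-y|<\eta\}.
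\]
By \eqref{e2lim} the integral of the right-hand side over $J_\delta$ is at most $96/(\pi\delta)$. This bound is independent of $\eta$, so $\rho\in L^2(J_\delta\times\RR^3)$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Convergent subsequences exist by Lemma \ref{tight}, and their limits solve \eqref{VP} by Proposition \ref{limitVP}. These limits are equilibria with ends $\pi$ by Proposition \ref{nash}. By Proposition \ref{uniq} their density is determined by $\pi$ and $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Phi$ be the potential of $f$, and put
\[
\mathcal S(\gamma)=\int_0^T\Big(\frac12|\dot\gamma|^2+\Phi(t,\gamma)\Big)dt .
\]
For any given ends, $\mathcal S$ has a minimizer, which is a characteristic. Conversely, if $\gamma$ is a characteristic and $\xi\in H^1_0$, Taylor's formula and \eqref{H} give
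\begin{equation}\label{convex}
\mathcal S(\gamma+\xi)\ge\mathcal S(\gamma)+\frac\kappa2\int_0^T|\dot\xi|^2dt .
\end{equation}
So there is exactly one characteristic $\gamma_{x,y}$ from $x$ to $y$, and it is the only minimizer. Since $\nabla\Phi$ is bounded, characteristics with bounded ends are bounded in $C^2$. By uniqueness, $\gamma_{x,y}$ therefore depends continuously on $(x,y)$ in $C^1([0,T])$.

Let $P_f$ be the law of the characteristic whose initial datum has law $f_0$. Its marginals are the $f_t$, and it is the image of $\pi_f$ under $(x,y)\mapsto\gamma_{x,y}$. The functional $S_{P_f}$ differs from $\mathcal S$ by a function of the ends, so $P_f$ is an equilibrium by \eqref{convex}.

Let $P$ be a limit point of $P_n$. By Propositions \ref{nash} and \ref{uniq}, it is an equilibrium and $S_P=S_{P_f}$. Hence $P$ is concentrated on the paths $\gamma_{x,y}$. Since its ends are $\pi_f$, we have $P=P_f$. Thus $P_n\to P_f$, and $f^n_t\to f_t$ by Lemma \ref{tight}.

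Now take any indices $i_n$. The ends are bounded, so by Lemma \ref{tight} every subsequence of $q^n_{i_n}$ has a further subsequence which converges in $\cC$. By Proposition \ref{nash} its limit is some $\gamma_{x,y}$, which is also the limit of $\gamma^n_{i_n}$. So $q^n_{i_n}-\gamma^n_{i_n}\to0$ in $\cC$. As the indices are arbitrary, this proves the statement about the maximum over $i$.

It remains to prove \eqref{rate}. Here the $\gamma_i^n$ are independent with law $P_f$. For $i\ne j$ we have
\[
\EE\,\Phi(t,\gamma^n_i(t))=\EE\,|\gamma^n_i(t)-\gamma^n_j(t)|^{-1}=D(\rho_t),
\]
and therefore
\[
\EE\,\cA(\gamma^n)\le\EE\,\frac1n\sum_i\mathcal S(\gamma^n_i)-\frac12\int_0^TD(\rho_t)\,dt .
\]
On the other hand, minimality, Lemma \ref{smear} and \eqref{convex} give
\[
\cA(\gamma^n)\ge\cA(q^n)\ge\frac1n\sum_i\Big(\mathcal S(\gamma^n_i)+\frac\kappa2\int_0^T|\dot q^n_i-\dot\gamma_i^n|^2dt\Big)-\frac12\int_0^TD(\rho_t)\,dt-Cn^{-2/3}.
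\]
Taking expectations and comparing the two inequalities, we obtain \eqref{rate}.
\end{proof}

\section{Minima with multiple choreography constraint}\label{sec6}

In this section we assume (a) and (b). The letter $C$ denotes constants which depend only on $\rho$ and $\Omega_\pm$, and $\bar p=\max_ip_i$. For $q\in\Lambda$ we have
\[
r_{\sigma(i)\sigma(j)}(t)=r_{ij}(t+\tau),
\]
so the Lagrangian is $\tau$-periodic and $\bar\cA=\langle L\rangle$. The empirical measures are $2\tau$-periodic, and $\tau\le\pi/\Omega_-$.

The function $\Omega(r)$ is continuous and nonincreasing, because $\Omega(r)^2$ is a constant multiple of the mean of $\rho$ on the ball of radius $r$. The potential of $\rho$ satisfies $\nabla\Phi(x)=-\Omega(|x|)^2x$. For $s\in(0,1]$, let $r(s)$ be the least radius with $M(r(s))=s$. The function $r(s)$ is continuous and increasing, and $r(s)\ge s^{1/3}/C$. By \eqref{shell},
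\begin{equation}\label{W}
W:=\int_0^1\frac s{r(s)}\,ds=\frac12D(\rho)=\int\Omega(|x|)^2|x|^2\rho(x)\,dx .
\end{equation}

\begin{lemma}\label{upper}
The infimum of $\bar\cA$ on $\Lambda$ is finite, and its upper limit as $n\to\infty$ is at most $\frac32W$.
\end{lemma}

\begin{proof}
Label the bodies so that $\Omega_1\ge\dots\ge\Omega_n$ and each cycle has consecutive labels. By (a), $\Omega_{\lceil ns\rceil}\to\Omega(r(s))$ for every $s\in(0,1)$. To a cycle whose last label is $m$ we assign the radius $r(m/n)$, and we denote by $r_i$ the radius assigned to the body $i$. Then $r_i\ge r(i/n)$, and $r_{\lceil ns\rceil}\to r(s)$ by (b).

In each cycle choose one body $i$ and put
\[
q_i(t)=r_i\,R\,(\cos\Omega_it,\sin\Omega_it,0).
\]
The rotations $R$ are uniformly distributed in $SO(3)$ and independent for different cycles. The constraint determines the other bodies of the cycle, which form with $q_i$ a regular $p_i$-gon.

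The kinetic part of $L$ is $\frac1{2n}\sum\Omega_i^2r_i^2$, which tends to $W/2$. If $i<j$ lie in different cycles, then $\EE\,r_{ij}^{-1}=1/r_j$ by \eqref{shell}. These pairs contribute at most
\[
\frac1n\sum_j\frac{j/n}{r(j/n)}\to W .
\]
If $i\ne j$ lie in the same cycle, then $r_{ij}\ge4r_i/p_i$. These pairs contribute at most $\bar p^2n^{-2}\sum_i1/r_i\le C\bar p^2/n$, which tends to zero.
\end{proof}

By \eqref{poin} the mean action is coercive on $\Lambda$, so minimizers exist. Let $q=q^n$ be one of them. A path on an interval of length $\tau$ with the same ends as $q$ extends to an element of $\Lambda$. Hence $q$ is a minimizer with fixed ends on every such interval. By Proposition \ref{est} it is a collisionless solution of \eqref{newton}.

Since $\tau$ may tend to zero, Proposition \ref{est} alone does not give uniform bounds. We recover them by moving a whole cycle at once.

\begin{lemma}\label{perest}
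For every $i$ and all $s,t$ with $|t-s|\le1$,
\[
|\dot q_i(t)-\dot q_i(s)|\le C|t-s|^{1/3}+C(\bar p^5/n)^{1/3},\qquad|q_i(t)|+|\dot q_i(t)|\le C .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the cycle of $i$, and write $p=p_i$ and $\Omega=\Omega_i$. Add to $q_i$ the variation
\[
b\,R\,(\cos\Omega t,\sin\Omega t,0),
\]
where $b>0$ and $R$ is uniform in $SO(3)$. Extend it to $Z$ by the constraint, and leave the other bodies unchanged.

The expected kinetic term increases by $pb^2\Omega^2/(2n)$. At each time the displacement of a body of $Z$ is uniform on the sphere of radius $b$. The relative displacement of two bodies of $Z$ is also uniform on a sphere, so by \eqref{shell} their expected interaction does not increase. Minimality and \eqref{shell} then give
\[
\frac1{n^2}\sum_{m\in Z}\sum_{j\notin Z}\Big\langle\Big(\frac1{r_{mj}}-\frac1b\Big)_+\Big\rangle\le\frac{pb^2\Omega^2}{2n}.
\]
By the symmetry of $q$, the inner sum is the same for all $m\in Z$. We put $b=2a\eta$, divide by $a^2$ and integrate in $a$ using \eqref{ident}, as in Proposition \ref{est}. This yields
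\[
\Big\langle\frac1n\sum_{j\notin Z}\frac{\one_{\{r_{ij}\le\eta\}}}{r_{ij}^2}\Big\rangle\le8\Omega^2\eta .
\]
The function in brackets has period $p\tau=\pi/\Omega$. Hence, on any interval $I$ of length at most $1$,
\begin{equation}\label{outer}
\frac1n\sum_{j\notin Z}\int_I\frac{dt}{r_{ij}^2}\le C\eta+\frac{|I|}{\eta^2}.
\end{equation}

For the bodies of $Z$ we use \eqref{e2}. Cover $I$ by at most $1+2/\tau$ intervals of length $\tau/2$, each being the middle half of an interval of length $\tau$. Since $1/\tau=p\Omega/\pi\le Cp$, we obtain for every $\eta'>0$
\begin{equation}\label{inner}
\frac1n\sum_{j\in Z\setminus\{i\}}\int_I\frac{dt}{r_{ij}^2}\le\Big(1+\frac2\tau\Big)\frac{64\eta'}\tau+\frac p{n\eta'^2}\le Cp^2\eta'+\frac p{n\eta'^2}.
\end{equation}
The first inequality of the lemma follows from \eqref{newton}, \eqref{outer} and \eqref{inner}, with $\eta=|I|^{1/3}$ and $\eta'=(pn)^{-1/3}$. The second follows from the first, because $\dot q_i$ and $q_i$ change sign after the time $\pi/\Omega\le\pi/\Omega_-$.
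\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For $\omega\in[\Omega_-,\Omega_+]$ put
\[
e(\omega)=\min_{x\in\RR^3}\Big(\frac12\omega^2|x|^2+\Phi(x)\Big).
\]
The radial derivative of the function to be minimized is $r(\omega^2-\Omega(r)^2)$. Since $\Omega$ is nonincreasing, for $\omega=\Omega(r_0)$ the minimum is attained at $|x|=r_0$. By (a) and \eqref{W},
\begin{equation}\label{esum}
\frac1n\sum_ie(\Omega_i)\to\int\Big(\frac12\Omega(|x|)^2|x|^2+\Phi(x)\Big)\rho(x)\,dx=\frac52W .
\end{equation}
For a path with $\gamma(t+\pi/\omega)=-\gamma(t)$, define
\begin{align*}
\Delta(\omega,\gamma)&=\Big\langle\frac12|\dot\gamma|^2+\Phi(\gamma)\Big\rangle-e(\omega)\\
&=\frac12\big\langle|\dot\gamma|^2-\omega^2|\gamma|^2\big\rangle+\Big\langle\frac12\omega^2|\gamma|^2+\Phi(\gamma)-e(\omega)\Big\rangle .
\end{align*}
Both terms in the last line are nonnegative, the first by \eqref{poin}. By Lemma \ref{smear},
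\[
\bar\cA(q^n)\ge\frac1n\sum_ie(\Omega_i)-W+\frac1n\sum_i\Delta(\Omega_i,q_i^n)+\frac12\big\langle D(\tilde\rho^n_t-\rho)\big\rangle-Cn^{-2/3}.
\]
Comparing this with Lemma \ref{upper} and \eqref{esum}, we conclude that $\bar\cA(q^n)\to\frac32W=\frac34D(\rho)$, and that
\begin{equation}\label{defects}
\frac1n\sum_i\Delta(\Omega_i,q^n_i)\to0,\qquad\big\langle D(\tilde\rho^n_t-\rho)\big\rangle\to0 .
\end{equation}

By Lemma \ref{perest} and (b), the set of all the paths $q^n_i$ is relatively compact in $C^1(\RR,\RR^3)$, with the topology of locally uniform convergence. So every subsequence of the measures $\frac1n\sum_i\delta_{(\Omega_i,q_i^n)}$ has a further subsequence converging to a probability measure $Q$. Along it, $f^n_t$ converges locally uniformly in $t$ to the law $f_t$ of $(\gamma(t),\dot\gamma(t))$ under $Q$.

The function $D(\tilde\rho^n_t-\rho)$ has period $2\tau\le2\pi/\Omega_-$. By \eqref{defects}, its integral over any bounded interval tends to zero. By \eqref{posdef}, the spatial marginal of $f_t$ is $\rho$ for almost every $t$, and hence for every $t$. This holds for all limit points, and $\rho^n_t$ is periodic with a bounded period. Therefore $\sup_td(\rho_t^n,\rho)\to0$.

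The relation $\gamma(t+\pi/\omega)=-\gamma(t)$ defines a closed set of pairs $(\omega,\gamma)$, on which $\Delta$ is continuous. By \eqref{defects}, $\Delta=0$ on the support of $Q$. On this support we thus have
\[
\gamma(t)=a\cos\omega t+b\sin\omega t,
\]
and for every $t$ the point $\gamma(t)$ minimizes $\frac12\omega^2|x|^2+\Phi(x)$. It follows that $\nabla\Phi(\gamma)=-\omega^2\gamma=\ddot\gamma$. So $f_t$ is transported by the characteristics of $\Phi$. Since its density is $\rho$, it is a weak solution of \eqref{VP}.

Suppose now that $\rho$ is not constant near the origin. Then $\Omega(r)$ is strictly decreasing. For each $\omega$ the minimum $e(\omega)$ is attained at a single radius, so the paths in the support of $Q$ are circles centred at the origin. Moreover $\nu$ has no atoms. This forces $\tau\to0$, because for $\tau\ge\tau_0$ the numbers $\Omega_i$ take at most $\pi/(\Omega_-\tau_0)$ values. As $f^n_t$ has period $2\tau$, the limit $f$ is stationary and the convergence is uniform on $\RR$.

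Being stationary, $f$ is a mixture of uniform measures on oriented circular orbits. Let $\mu$ be the joint law of their radius $r$ and their oriented unit normal $N$. The mean of a spherical harmonic $Y_l$ of degree $l$ on the great circle with normal $N$ is $c_lY_l(N)$. Here $c_l$ is the value at $0$ of the Legendre polynomial of degree $l$, which is nonzero for even $l$. Since $\rho$ is radial, we get
\[
\int g(r)Y_l(N)\,d\mu=0
\]
for every continuous $g$ and every even $l\ge2$. Hence the average of $\mu$ and of its image under $N\mapsto-N$ is the product of the radial law of $\rho$ and the uniform measure on the sphere. Changing $N$ into $-N$ reverses the velocities, so this says that $f(x,v)+f(x,-v)=2f_E(x,v)$.
\end{proof}

For $\nu=\delta_1$ the density $\rho$ is uniform on the unit ball, $r(s)=s^{1/3}$ and $W=3/5$. This gives the value $9/10$ stated in the introduction.

\section{Further comments}\label{sec7}

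Some restriction such as (b) is necessary in Theorem \ref{thm3}. Let $n$ be odd, let $\sigma$ be a single cycle and let $\tau=\pi/n$. Then $\Lambda$ consists of simple choreographies and contains the rotating polygon, so by the theorem of \cite{BT} the minimizer is this polygon. Its radius grows like $(\log n)^{1/3}$, and it has no limit density. We do not claim that the exponent $1/5$ is optimal.

The assumptions that $\rho$ is bounded and compactly supported can be removed by approximation. Any radial nonincreasing probability density, for instance Plummer's, is a weak limit of bounded, compactly supported ones of the same kind. By a diagonal argument it is the limit, uniformly in time, of the densities of a sequence of periodic minimizers.

The restriction on time in Theorem \ref{thm1} reflects a real limitation of minimizers with fixed ends. By Proposition \ref{nash}, the characteristics of a limit of minimizers are themselves minimizing. So a solution of \eqref{VP} cannot be obtained in this way once a set of its characteristics of positive measure has passed a conjugate point. Condition \eqref{H} is a convenient way of ensuring that each characteristic is the only minimizer between its ends, and the proof that $f^n_t\to f_t$ uses nothing more.

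To approximate a general solution on a longer interval one would need saddle points of the action whose Morse index is proportional to $n$. Whether such solutions of \eqref{newton} can be found satisfying an estimate like \eqref{e2} is left open here, as is the problem of typical initial data.

\end{document}
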